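\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[left=1.3in,top=1in,right=1.3in,bottom=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathscr M}
\newcommand{\sA}{\mathscr A}
\newcommand{\BB}{\mathscr B}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
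\newcommand{\qq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isog}{Isog}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Nowhere density of Hecke orbits]{Nowhere density of Hecke orbits of subvarieties in the $p$-adic topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a Shimura variety of Hodge type over $\Cp$ and $Z\subset S$ a closed subvariety of smaller dimension. A folklore conjecture predicts that the union of all Hecke translates of $Z$ is nowhere dense in $S(\Cp)$. Fu \cite{Fu26} recently proved this for projective Shimura varieties that are uniformised by Drinfeld spaces.

We prove the conjecture for all Hilbert modular varieties at all unramified primes, and for all products of modular curves at all primes. For every Shimura variety of Hodge type and every prime $p$, we prove it for the translates whose component at $p$ is bounded, in particular for the prime-to-$p$ Hecke orbit. The subvariety is arbitrary, and no Newton stratum and no point of bad reduction is excluded. The proofs use the action of wild inertia and liftings of Frobenius.
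\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and first reductions}\label{sIntro}

Let $(G,X)$ be a Shimura datum of Hodge type and $K\subset G(\Af)$ a neat compact open subgroup. Let $S$ be the base change of the Shimura variety of level $K$ along an embedding of the reflex field into $\Cp$. Given a closed subvariety $Z\subset S$ and $g\in G(\Af)$, the \emph{Hecke translate} $T_g(Z)$ is obtained by pulling $Z$ back to the Shimura tower, translating by $g$ and projecting to $S$. Subvarieties may be reducible and need not be defined over $\overline{\Q}_p$. A folklore conjecture, for which we refer to \cite[\S1]{Fu26} and the references there, asserts that if $\dim Z<\dim S$, then
\[
\bigcup_{g\in G(\Af)}T_g(Z)(\Cp)\quad\text{is nowhere dense in }S(\Cp).
\]
Over the complex numbers the opposite holds: the Hecke orbit of a single point is already dense. Over $\Cp$ the union is clearly meagre, but this says nothing about the countable set of algebraic points. The conjecture asks for much more, namely for one ball, inside any given open set, that avoids all the translates at once.

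\medskip

Two kinds of results are available. The theorem of Maulik and Poonen \cite{MP12} on the jumping of N\'eron--Severi groups applies, in a setting of good reduction, when $Z$ is a point or carries extra endomorphisms; this is explained in \cite{Fu26}. For arbitrary $Z$, Fu \cite{Fu26} proves the conjecture for certain projective unitary Shimura varieties at the places where they are uniformised by products of Drinfeld spaces. That proof rests on the compactness of $Z$ and on the properness of a group action on the period domain. Neither is available for a surface as simple as the product of two modular curves.

\medskip

Here we settle the conjecture for Hilbert modular varieties, and products of such, at every prime that is unramified in the totally real fields involved. This includes products of modular curves at every prime. For general Shimura varieties of Hodge type we settle, at every prime, the form of the conjecture in which the $p$-component of $g$ is bounded. This is the whole conjecture if $G^{\mathrm{ad}}(\Q_p)$ is compact. We do not prove the conjecture in general. In particular we leave open the case of Siegel varieties of genus at least two with isogenies of unbounded $p$-power degree.

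Several ideas are borrowed. Treating the part prime to $p$ through its mild ramification, and the $p$-part by a separate Galois argument, is the plan of Raynaud's proof of the Manin--Mumford conjecture \cite{Ray83}. The Noetherian argument in Lemma \ref{lNoether} is a device of Denef and van den Dries \cite{DvdD88}. That division by the canonical subgroup lifts Frobenius goes back to Lubin and Katz \cite{Kat73}. Iterating the inverse of this lifting, and using the Hodge--Tate map to move points into its domain, are ideas from Scholze's work on the anticanonical tower \cite{Sch15}.

\medskip

The paper is organised as follows. In Section \ref{sInertia} we construct a ball on which no analytic function of bounded degree with suitably invariant coefficients can vanish (Proposition \ref{pCriterion}).

In Section \ref{sBounded} we apply this to Shimura varieties of Hodge type. The results are Theorem \ref{tBounded} and Corollary \ref{cAnisotropic}.

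The result for Hilbert modular varieties is Theorem \ref{tHilbert} in Section \ref{sHilbert}, and its proof takes up the rest of the paper. We describe the partial liftings of Frobenius in Section \ref{sFrobenius}, follow balls along their iterated preimages in Section \ref{sEstimates}, and reduce arbitrary isogenies to these in Section \ref{sIsogenies}.

\begin{remark}\label{rLevel}
A finite \'etale map of varieties over $\Cp$ is a finite covering map on $\Cp$-points. Images and preimages of nowhere dense sets under it are therefore nowhere dense. It follows that, for a fixed subset $\Omega\subset G(\Af)$, the assertion that $\bigcup_{g\in\Omega}T_g(Z)$ is nowhere dense for all $Z$ of smaller dimension does not depend on $K$.

Suppose that the image of $\Omega$ in $G^{\mathrm{ad}}(\Q_p)$ is relatively compact, and let $Z_G$ be the centre of $G$. As $Z_G$ has finite class number, $\Omega$ is covered by finitely many sets $K\,Z_G(\Q)\,g_i\,G(\Af^p)$. Replacing $Z$ by $\bigcup_iT_{g_i}(Z)$ reduces the assertion for $\Omega$ to the one for $G(\Af^p)$.
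\end{remark}

\begin{notation}\label{nBasic}
We write $\OO$, $\mm$ and $k=\overline{\F}_p$ for the valuation ring of $\Cp$, its maximal ideal and its residue field, and $W=W(k)$. The valuation is normalised by $\val(p)=1$. The valuation of a vector, matrix or power series is the infimum of the valuations of its entries or coefficients. An exponent $(p)$ on a vector or matrix means that each entry is raised to the $p$-th power.

A \emph{polydisc} is a set $P=\prod_j(a_j+\varpi_j\OO)$ with $\varpi_j\neq0$; its radii are the $|\varpi_j|$. A nonzero analytic function $h$ on $P$ is a restricted power series in the normalised coordinates $(w_j-a_j)/\varpi_j$. We denote its Gauss norm by $\|h\|_P$. After scaling to norm one it reduces to a nonzero polynomial over $k$, whose total degree we call $\deg_Ph$. The subscript is omitted if $P=\OO^n$. Throughout,
\[
\eta=1/20,\qquad \eps=1/1000 .
\]
\end{notation}

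In each proof we choose a base point that is algebraic over $\Q_p$. It determines the following data.

\begin{assumption}\label{aGamma}
An abelian variety $A_0\neq0$ over a finite extension $E\subset\Cp$ of $\Q_p$ is given. We let $\Gamma$ be the group of elements of the wild inertia group of $E$ that fix all torsion points of $A_0$, and we put $L=\Cp^{\Gamma}$.
\end{assumption}

The field $L$ is the completion of an algebraic extension of $E$ that contains the maximal tame extension and, by the Weil pairing, $\mu_{p^\infty}$. Hence $W\subset L$, the value group of $L$ is $\Q$, and Frobenius is surjective on $\OO_L/p$. In particular
\begin{equation}\label{eRoots}
L^\times=(L^\times)^p\,(1+p\OO_L).
\end{equation}
For $t\in\Q$ we write $p^t$ for an element of $L$ of valuation $t$.

\section{Balls without zeros from wild inertia}\label{sInertia}

We keep Assumption \ref{aGamma}. The first point is that $\Gamma$ is still large enough to move a point through any prescribed finite grid.

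\begin{lemma}\label{lGrid}
Let $\Gamma'\subset\Gamma$ be an open subgroup and $q$ a power of $p$. There is an $\alpha\in\Cp^n$ with $\val(\alpha)\ge-\eta$ such that $\sigma\alpha-\alpha\in\OO^n$ for all $\sigma\in\Gamma'$, and such that the reductions of these vectors run through $\F_q^n$.
\end{lemma}

\begin{proof}
Let $I$ be the wild inertia group of $E$. By the semistable reduction theorem, an open subgroup of $I$ fixes the torsion of $A_0$ of order prime to $p$. So an open subgroup of $I/\Gamma$ embeds into $\GL(T_pA_0)$, and $I/\Gamma$ is topologically finitely generated. The group $I$ is not \cite{Iwa55}. Hence neither $\Gamma$ nor $\Gamma'$ is. By the Burnside basis theorem the pro-$p$ group $\Gamma'$ admits a continuous surjection $\chi\colon\Gamma'\to\F_q^n$.

Let $L_2/L_1$ be the corresponding extension of subfields of $\overline{\Q}_p$. It comes by base change from an extension of a field that is finite over $\Q_p(\mu_{p^\infty})$. For such fields the image of the trace on integers contains the maximal ideal \cite[\S3.2, Prop.~9]{Tat67}. So there is a $\theta\in\OO_{L_2}$ with $\val(\Tr\theta)\le\eta$. With brackets denoting Teichm\"uller lifts, put
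\[
\alpha=-\frac1{\Tr\theta}\sum_{\tau\in\mathrm{Gal}(L_2/L_1)}[\chi(\tau)]\,\tau\theta .
\]
Teichm\"uller lifts are fixed by inertia and are additive modulo $p$. Therefore $\sigma\alpha-\alpha\equiv[\chi(\sigma)]\pmod{p^{1-\eta}}$.
\end{proof}

\begin{lemma}\label{lShrink}
Let $h\ne0$ be analytic on $\OO^n$ and let $P\subset\OO^n$ be a polydisc whose radii are at least $\lambda$. Then $\|h\|_P\ge\lambda^{\deg h}\|h\|$. If the radii are all equal, then $\deg_Ph\le\deg h$.
\end{lemma}

\begin{proof}
A translation of $\OO^n$ changes neither $\|h\|$ nor $\deg h$, so we may suppose that $0\in P$. Some coefficient of $h$ in degree $\deg h$ has absolute value $\|h\|$, and all coefficients in higher degree are smaller. Both claims follow on rescaling the variables.
\end{proof}

\begin{proposition}\label{pCriterion}
Let $c_1,\dots,c_r\in\Cp$ be linearly independent over $L$, and let $D\ge1$. There is a point $w^*\in\OO^n$ with the following property.

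Let $e_1,\dots,e_n\ge0$ be integers, and let $h=\sum_ic_ih_i\ne0$, where the $h_i$ are analytic on $\OO^n$ and have coefficients in $L$. Suppose that $\deg h\le D$, and that $\deg_Ph\le D$ for every polydisc $P\subset\OO^n$ with radii $|p|^{\eta/p^{e_j}}$. Then $h(w)\neq0$ for every $w\in\OO^n$ with
\[
w_j^{p^{e_j}}\equiv w^*_j\pmod{p^{2\eta}},\qquad j=1,\dots,n .
\]
\end{proposition}

It is essential that $w^*$ depends neither on $h$ nor on the $e_j$.

\begin{proof}
All norms on a finite-dimensional space over the complete field $L$ are equivalent. So there is a $\kappa>0$ with $|\sum c_ia_i|\ge\kappa\max|a_i|$ for all $a\in L^r$. Let $\Gamma'$ be the open subgroup of those $\sigma\in\Gamma$ with
\[
|\sigma c_i-c_i|<\kappa\,|p|^{\eta D}\quad\text{for all }i .
\]
Apply Lemma \ref{lGrid} with some $q>D$ and put $w^*=p^\eta\alpha$.

Let $h$, the $e_j$ and $w$ be as in the statement. Choose $\varpi_j\in\Cp$ with $\varpi_j^{p^{e_j}}=p^\eta$, and let $P=\prod_j(w_j+\varpi_j\OO)$. For $\sigma\in\Gamma'$ we have
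\[
(\sigma w_j-w_j)^{p^{e_j}}\equiv\sigma w^*_j-w^*_j=p^\eta(\sigma\alpha_j-\alpha_j)\pmod{p^{2\eta}} .
\]
Thus the points $\sigma w$ lie in $P$, and their normalised coordinates reduce to all of $\F_q^n$. By Lemma \ref{lShrink} and the choice of $\kappa$,
\[
\|h\|_P\ge|p|^{\eta D}\|h\|\ge\kappa\,|p|^{\eta D}\max_i\|h_i\| .
\]
Suppose that $h(w)=0$. Applying $\sigma$ gives $\sum_i\sigma(c_i)h_i(\sigma w)=0$, so that
\[
|h(\sigma w)|=\Bigl|\sum_i(c_i-\sigma c_i)\,h_i(\sigma w)\Bigr|<\|h\|_P .
\]
The reduction of $h$ on $P$ is then a nonzero polynomial of degree less than $q$ that vanishes on $\F_q^n$. This is impossible.
\end{proof}

\section{Nowhere density if the component at $p$ is bounded}\label{sBounded}

To include points of bad reduction we use logarithmic residue discs. Let $\overline Y$ be a smooth proper algebraic space of relative dimension $N$ over $W$, and $Y$ the complement of a relative normal crossings divisor. Cover $\overline Y$ by finitely many affine \'etale charts $U$, each with \'etale coordinates $t_1,\dots,t_N$ in which the boundary is $t_1\cdots t_m=0$. A point $y\in Y(\Cp)$ extends to an $\OO$-point of $\overline Y$, and this lifts to one of the charts. Put
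\[
T_i=\frac{t_i}{t_i(y)}-1\quad(i\le m),\qquad T_i=t_i-t_i(y)\quad(i>m).
\]

\begin{definition}\label{dDisc}
The \emph{disc} $\Delta(y)\subset Y(\Cp)$ consists of the points of $U(\OO)$ that have the same reduction as $y$ and at which all $T_i$ lie in $\mm$. An \emph{integral isomorphism} is a tuple of power series over $\OO$ without constant terms whose linear part is invertible over $\OO$.
\end{definition}

The coordinates $T$ identify $\Delta(y)$ with $\mm^N$, and $\Delta(y')=\Delta(y)$ for $y'\in\Delta(y)$. If $y$ is an $L$-point, so is its lift to the chart, because $\OO_L$ is complete with residue field $k$. The coordinates are then defined over $L$.

\begin{lemma}\label{lLogEtale}
Let $\pi\colon\overline Y_1\to\overline Y$ be a morphism of such spaces with $\pi^{-1}(Y)=Y_1$ that induces an isomorphism on logarithmic differentials. For $y\in Y_1(\Cp)$ it restricts to an integral isomorphism $\Delta(y)\to\Delta(\pi y)$, which is defined over $L$ if $y$ is.
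\end{lemma}

\begin{proof}
Every element of the completed local ring at the reduction of $y$ expands on $\Delta(y)$ as a series in $\OO[[T]]$. A boundary coordinate of $\overline Y$ pulls back to a unit of this ring times a monomial in the boundary coordinates of $\overline Y_1$. So the coordinates of $\Delta(\pi y)$ pull back to series in $\OO[[T]]$ without constant terms. Their linear part is the matrix of $\pi^*$ on logarithmic differentials at $y$.
\end{proof}

Taking for $\pi$ the identity shows that $\Delta(y)$ does not depend on the chart. We shall use Lemma \ref{lLogEtale} for Siegel varieties of neat level prime to $p$. These have smooth projective toroidal compactifications over $W$. Both projections of a prime-to-$p$ Hecke correspondence extend to a suitable smooth toroidal compactification of its source, and the universal quasi-isogeny extends to the semi-abelian schemes. By the extended Kodaira--Spencer isomorphism, both projections then induce isomorphisms on logarithmic differentials. See \cite[Ch.~IV and V]{FC90} and \cite[Thm.~6.4.1.1, Prop.~6.4.3.4]{Lan13}.

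\begin{theorem}\label{tBounded}
Let $p$ be any prime, $S$ a Shimura variety of Hodge type over $\Cp$ of neat level, and $Z\subset S$ a closed subvariety with $\dim Z<\dim S$. Let $\Omega\subset G(\Af)$ have relatively compact image in $G^{\mathrm{ad}}(\Q_p)$. Then $\bigcup_{g\in\Omega}T_g(Z)(\Cp)$ is nowhere dense in $S(\Cp)$.
\end{theorem}

\begin{proof}
Put $n=\dim S$ and fix a symplectic embedding $G\subset\mathrm{GSp}$. By Remark \ref{rLevel} we may assume that $\Omega=G(\Af^p)$ and $K=K'\cap G(\Af)$, where $K'=\mathrm{GSp}(\Z_p)K'^p$ is neat. Let $\sA$ be the Siegel variety of level $K'$, with smooth projective toroidal compactification $\overline\sA$ over $W$. Let $i\colon S\to\sA_{\Cp}$ be the natural finite map.

Choose a section $f$ over $\Cp$ of an ample line bundle on $\overline\sA$ that vanishes on $i(Z)$ but on no component of $i(S)$. We take the charts so small that the line bundle is trivial on them, and regard $f$ as a function on each chart.

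Let $V\subset S(\Cp)$ be open and nonempty. Choose $x_0\in V$, algebraic over $\Q_p$, at which the differential of $i$ is injective. Apply Assumption \ref{aGamma} to the abelian variety at $x_0$. Write $f=\sum c_lf_l$, with the $f_l$ defined over $L$ and the $c_l$ linearly independent over $L$. Take a local parametrisation of $S$ at $x_0$, make a linear change of variables and rescale. This gives an open immersion $\iota\colon\OO^n\to V$ over $L$, with $\iota(0)=x_0$, such that $i\iota$ has image in $\Delta(ix_0)$ and
\begin{equation}\label{eShape}
T(i\iota(w))=\varpi\bigl(Bw+pR(w)\bigr).
\end{equation}
Here $\val(\varpi)\ge1$, the matrix $B$ is integral and injective modulo $\mm$, and $R$ is a tuple of restricted power series over $\OO$.

\medskip

Suppose that $x=\iota(w^0)$ lies in $T_g(Z)$, where $g\in G(\Af^p)$. Let $S_1$ and $\sA_1$ have the levels $K_1=K\cap g^{-1}Kg$ and $K_1'=K'\cap g^{-1}K'g$. On either variety let $\pi_1$ be the change of level and $\pi_2$ the map induced by $g^{-1}$. There is a point $\tilde x\in S_1(\Cp)$ with $\pi_1\tilde x=x$ and $\pi_2\tilde x\in Z$. By Lemma \ref{lLogEtale}, $\pi_1$ maps the disc around the image of $\tilde x$ in $\sA_1$ isomorphically onto $\Delta(ix_0)$. Let $s$ be the inverse map. The point $s(ix_0)$ is given by a level structure on $A_0$, so it is an $L$-point. Hence so is $y_0=\pi_2s(ix_0)$, and
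\[
\psi=\pi_2s\colon\Delta(ix_0)\to\Delta(y_0)
\]
is an integral isomorphism over $L$.

Since $K/K_1\to K'/K_1'$ is injective, $S_1$ is open and closed in $S\times_\sA\sA_1$. The section of this fibre product that $s$ defines over $\iota(\OO^n)$ passes through $\tilde x$. A polydisc is connected as a rigid space, so the section lies in $S_1$. Composing with $\pi_2$ we obtain an \'etale map $j\colon\OO^n\to S$ with $ij=\psi i\iota$ and $j(w^0)\in Z$. The function
\[
h=f\circ ij=\sum_lc_l\,(f_l\circ\psi i\iota)
\]
is nonzero and vanishes at $w^0$, and the $f_l\circ\psi i\iota$ have coefficients in $L$.

\medskip

We claim that $\deg h$ is bounded independently of $g$ and $x$. As $\psi$ is an integral isomorphism and $\val(\varpi)\ge1$, the map $T\circ ij$ again has the shape \eqref{eShape}. So there is a linear map $\lambda$ such that $u=\lambda(T(ij(w)))$ is congruent to $w$ modulo $p$. Then $u$ is a system of coordinates on $\OO^n$, the map $j$ is an open immersion, and $\deg h$ may be computed in the coordinates $u$.

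Choose an affine line $\ell$ over $\OO$ such that the reduction of $h$ keeps its degree on the reduction of $\ell$. By Weierstrass preparation, $h$ has $\deg h$ zeros on $\ell$, counted with multiplicity. Let $U$ be the chart used for $y_0$. These zeros are isolated points, with the same multiplicities, of the subscheme of $S\times_{\overline\sA}U$ given by
\[
f=0,\qquad\lambda(T)\in\ell .
\]
The ambient variety is smooth, affine and of dimension $n$, and it is one of finitely many. The second condition consists of $n-1$ equations of degree one in $t_1,\dots,t_N$. B\'ezout's theorem therefore bounds $\deg h$ by a number $D$ that depends only on $i$, $f$ and the charts.

Now let $w^*$ be the point given by Proposition \ref{pCriterion} for the $c_l$ and $D$. By Lemma \ref{lShrink} the proposition applies to $h$ with all $e_j=0$. It shows that $w^0\not\equiv w^*\pmod{p^{2\eta}}$. So the open subset $\iota(w^*+p^{2\eta}\OO^n)$ of $V$ meets no $T_g(Z)$.
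\end{proof}

\begin{corollary}\label{cAnisotropic}
If $G^{\mathrm{ad}}(\Q_p)$ is compact, the full Hecke orbit of $Z$ is nowhere dense in $S(\Cp)$.\qed
\end{corollary}

This applies, for example, to the unitary similitude group of a central division algebra over an imaginary quadratic field, if $p$ splits in the field and the algebra remains a division algebra above $p$. No condition on the signature or on the local invariant is needed.

\section{The full Hecke orbit on Hilbert modular varieties}\label{sHilbert}

From now on $F$ is a finite product of totally real fields in each of which $p$ is unramified, and $n=[F:\Q]$. For a prime $\pp$ of $F$ above $p$ we put $d_\pp=[F_\pp:\Q_p]$.

If $F$ is a field, let $\MM$ be the moduli scheme over $W$ of abelian schemes with real multiplication by $\OO_F$, a $\mathfrak c$-polarisation and a full level $N$ structure. Here $N\ge3$ is a fixed integer prime to $p$, and $\mathfrak c$ runs through representatives, prime to $p$, of the narrow class group. The scheme $\MM$ is smooth and has a smooth proper toroidal compactification \cite{Rap78}. For general $F$ we take the product over the factors. Thus $F=\Q^n$ gives a product of $n$ modular curves.

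We write $A_y$ for the abelian variety at $y\in\MM(\Cp)$. All isogenies are understood to be $\OO_F$-linear.

\begin{theorem}\label{tHilbert}
Let $Z\subset\MM_{\Cp}$ be a closed subvariety with $\dim Z<n$. Then
\[
\Isog(Z)=\{x\in\MM(\Cp)\mid A_x\text{ is isogenous to }A_z\text{ for some }z\in Z(\Cp)\}
\]
is nowhere dense in $\MM(\Cp)$.
\end{theorem}

\begin{remark}\label{rStrategy}
The set $\Isog(Z)$ contains all Hecke translates of $Z$, whether these are formed with $\mathrm{Res}_{F/\Q}\GL_2$ or with its subgroup of elements of rational determinant. By Remark \ref{rLevel}, Theorem \ref{tHilbert} thus proves the conjecture for both groups at every neat level.

The proof of Theorem \ref{tBounded} does not carry over, because Hecke correspondences at $p$ do not split over a fixed ball. We shall show that, near a sufficiently general point and apart from a bounded part, they are built from liftings of Frobenius. Inverting these liftings extracts $p$-power roots of the coordinates, up to small errors. The exponents $e_j$ in Proposition \ref{pCriterion} are there to absorb such roots.
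\end{remark}

The Hodge line bundle is ample on the minimal compactification. So we can fix, for the rest of the paper, a Hilbert modular form $f$ of parallel weight over $\OO$ that vanishes on $Z$ but on no component of $\MM_{\Cp}$. We need coordinates on the discs $\Delta(y)$ that separate the primes above $p$. They are not algebraic, and the next lemma takes the place of B\'ezout's theorem.

\begin{lemma}\label{lNoether}
Let $R$ be a Noetherian ring and $\Xi\in R[[T_1,\dots,T_n]]$. There is a $D$ such that $\deg\Xi^\rho(\varpi w)\le D$ for every homomorphism $\rho\colon R\to\OO$ with $\Xi^\rho\neq0$ and every nonzero $\varpi\in\mm$.
\end{lemma}

\begin{proof}
Choose $D$ such that the coefficients of $\Xi$ in degrees at most $D$ generate the ideal of all its coefficients. The largest absolute value of a coefficient of $\Xi^\rho$ is then attained in degree at most $D$. After the substitution, that coefficient is strictly larger than all those in degrees greater than $D$.
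\end{proof}

\begin{proposition}\label{pCoordinates}
For every $y\in\MM(\Cp)$ one can choose coordinates $T=(T_\pp)_{\pp\mid p}\colon\Delta(y)\to\prod_\pp\mm^{d_\pp}$ centred at $y$, and a trivialisation of the Hodge line bundle on $\Delta(y)$, such that the following hold.
\begin{enumerate}
\item
They are defined over every complete subfield of $\Cp$ that contains $W$ and over which $y$ is defined.
\item
There is a $D$, independent of $y$, such that the function $w\mapsto f(a+Mw)$ on $\OO^n$ has degree at most $D$ for all $a\in\mm^n$ and all $M\in\GL_n(\Cp)$ with entries in $\mm$.
\item
An isogeny $A_y\to A_{y'}$ of degree prime to $p$ deforms canonically along an isomorphism $\Delta(y)\to\Delta(y')$. This isomorphism is a product of integral isomorphisms, one in each group of variables $T_\pp$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $F$ is a field. Then $A_y$ has either good or totally degenerate reduction.

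\emph{Good reduction.} Cover the $p$-adic completion of $\MM$ by finitely many small affine open sets $\Spf R$. The completion of $\Spf R\times\Spf R$ along the diagonal is the deformation space of the universal abelian scheme $A/R$ with its $\OO_F$-action, since polarisation and level structure deform uniquely \cite[\S1]{Rap78}. By the Serre--Tate theorem \cite{Kat81} it is the product over $R$ of the deformation spaces of the groups $A[\pp^\infty]$ with their $\OO_F$-action. Each factor is a retract of the product and hence formally smooth. If $\Spf R$ is small enough, the factor is therefore of the form $\Spf R[[T_\pp]]$ with $d_\pp$ variables. We may also assume that the Hodge line bundle is trivial on $\Spf R$. A modular form over $W$ then has a Taylor expansion in $R[[T]]$.

A point $y$ of good reduction gives a homomorphism $\rho\colon R\to\OO$ for one of these rings. We obtain the coordinates on $\Delta(y)$, and the expansions of modular forms in them, by specialising along $\rho$. An isogeny of degree prime to $p$ identifies the $\pp$-divisible groups for each $\pp$, and hence their deformation spaces. This gives (c).

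\emph{Degenerate reduction.} By \cite[\S\S4--5]{Rap78}, the completion of the compactification along the boundary is covered by finitely many completed toric charts $\Spf R$, and $y$ gives a homomorphism $\rho\colon R\to\OO$ for one of them. Correspondingly, $A_y$ is the quotient of a torus with character group $\mathfrak a$ by a lattice $\mathfrak b$, where $\mathfrak a$ and $\mathfrak b$ are fractional ideals. The periods and the level structure are recorded by a homomorphism $q\colon Q\to\Cp^\times$, where $Q=N^{-1}\mathfrak{ab}$. We have
\[
\Delta(y)=q\cdot\Hom(Q,1+\mm)=q\cdot\prod_{\pp\mid p}\Hom_{\Z_p}(Q_\pp,1+\mm).
\]
For each chart fix $\Z_p$-bases of the completions $Q_\pp$, and let $\nu_1,\dots,\nu_n$ be their union. Put $T_i(qu)=u(\nu_i)-1$. A modular form over $W$ with Fourier expansion $\sum a_\nu q^\nu\in R$ expands on $\Delta(y)$ as the specialisation along $\rho$ of
\[
\sum_\nu a_\nu q^\nu\prod_i(1+T_i)^{m_i(\nu)}\in R[[T]],\qquad\text{where }\nu=\sum_im_i(\nu)\nu_i .
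\]
An isogeny $A_y\to A_{y'}$ is given by inclusions $\mathfrak a'\subset\mathfrak a$ and $\mathfrak b\subset\mathfrak b'$ such that $q$ and $q'$ agree on $\mathfrak a'\mathfrak b$. If its degree is prime to $p$, it identifies $Q_\pp$ with $Q'_\pp$ for all $\pp$, and it deforms along $qu\mapsto q'u$. This gives (c).

For general $F$ we take products of the discs and completed tensor products of the rings $R$, which are again Noetherian. Property (a) is clear from the construction.

For (b), write $f=\sum\gamma_lg_l$ with $\gamma_l\in\OO$ and modular forms $g_l$ over $W$. Let $\Xi_l\in R[[T]]$ be the expansion of $g_l$. Write $M=\varpi M'$ with $\varpi\in\mm$ and $M'$ integral. Now regard the $\gamma_l$ and the entries of $a$ and $M'$ as indeterminates, and apply Lemma \ref{lNoether} to the series $\sum_l\gamma_l\,\Xi_l(a+M'T)$ over the Noetherian ring $R[[a]][\gamma,M']$. Only finitely many rings $R$ occur, so (b) follows.
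\end{proof}

\section{Canonical subgroups and partial liftings of Frobenius}\label{sFrobenius}

Fix $\pp\mid p$ and write $d=d_\pp$. The letter $\beta$ runs through the $d$ embeddings $F_\pp\to\Cp$. For $A=A_y$ let $\omega_{A,\beta}$ be the $\beta$-part of the module of invariant differentials of the semi-abelian model of $A$ over $\OO$. It is free of rank one. For a finite $\OO_F$-submodule $H\subset A[\pp^\infty]$, let $\deg_\beta H$ be the valuation of the pull-back map $\omega_{A/H,\beta}\to\omega_{A,\beta}$. These partial degrees add up under composition of isogenies.

A \emph{line} is a one-dimensional $\OO_F/\pp$-subspace $H\subset A[\pp]$. There are $p^d+1$ lines. Since $p$ is a uniformiser at $\pp$,
\begin{equation}\label{eComplement}
\deg_\beta H+\deg_\beta(A[\pp]/H)=1 .
\end{equation}
After fixing identifications of polarisation modules once and for all, $A/H$ defines a point $y/H$ of $\MM(\Cp)$. The maps $(y,H)\mapsto y$ and $(y,H)\mapsto y/H$ are finite \'etale.

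Let $\nu_\pp(y)\in[0,1]$ be the largest valuation, truncated at $1$, of the $d$ partial Hasse invariants at $\pp$. It is zero exactly if the reduction of $A_y$ is ordinary or degenerate at $\pp$. We quote the following facts.

\begin{proposition}[Goren--Kassaei]\label{pCanonical}
Let $y\in\MM(\Cp)$, $A=A_y$ and $\nu=\nu_\pp(y)$.
\begin{enumerate}
\item
If $\nu\le\eps$, there is a distinguished line $C\subset A[\pp]$, the \emph{canonical} one, which varies analytically with $y$. One has $\deg_\beta C\ge1-\nu$ for all $\beta$. Modulo $p^{1-\nu}$, the line $C$ is the $\pp$-part of the kernel of Frobenius.
\item
If $\nu\le\eps$ and $H\neq C$ is another line, then $\nu_\pp(y/H)=\nu/p$, and $A[\pp]/H$ is the canonical line of $A/H$.
\item
If $H$ is a line with $\deg_\beta H\ge1-\eps$ for all $\beta$, then $\nu\le\eps$ and $H=C$.
\end{enumerate}
\end{proposition}

For good reduction this is contained in \cite[\S\S5.3--5.4]{GK12}, where the valuations attached to $(A,H)$ are the numbers $1-\deg_\beta H$; see also \cite{Far11}, and \cite{Kat73} for elliptic curves. The statements involve only $A[\pp^\infty]$, and the other factors can be deformed independently, so it is immaterial that \cite{GK12} treats all primes above $p$ together. For degenerate reduction $C$ is the $\pp$-torsion of the torus, and the statements are immediate.

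On the locus $\nu_\pp\le\eps$ we define $\varphi_\pp(y)=y/C$. By (b), the points $y'$ with $\nu_\pp(y')\le\eps/p$ and $\varphi_\pp(y')=y$ correspond to the non-canonical lines of $A_y$, and they satisfy $\nu_\pp(y')=\nu_\pp(y)/p$. We call them the \emph{preimages} of $y$. They form a finite \'etale cover of degree $p^d$ of the locus $\nu_\pp\le\eps$.

\begin{proposition}\label{pShape}
Let $L$ be as in Assumption \ref{aGamma}, and let $y\in\MM(L)$ have $\nu=\nu_\pp(y)\le\eps$. On the subset $\val(T_\pp)>\nu$ of $\Delta(y)$ the function $\nu_\pp$ is constant, and $\varphi_\pp$ maps this subset into $\Delta(\varphi_\pp y)$. The map is defined over $L$ and is a product of maps in the separate groups of variables. For $\qq\neq\pp$ the factor is an integral isomorphism. The factor at $\pp$ has the form
\[
\Phi(T)=\Psi(T^{(p)})+\sum_{j\ge1}\Theta_j(T),
\]
where
\begin{enumerate}
\item $\Psi$ is an integral isomorphism over $L$;
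\item $\Theta_j$ is homogeneous of degree $j$, and $\val(\Theta_j)\ge1-\nu-j\nu$;
\item the elementary divisors of the matrix $\Theta_1$ have valuations in $[1-2\nu,1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $F$ is a field. If the reduction is degenerate, dividing by $C$ replaces $Q$ by $\pp Q$ and $q$ by its restriction. Up to integral isomorphisms, the factors at $\qq\neq\pp$ are then the identity and the factor at $\pp$ is $T_i\mapsto(1+T_i)^p-1$. All claims follow.

Let the reduction be good, and let $y'$ be a point of the given subset. Write $\mathcal G_y$ and $\mathcal G_{y'}$ for the $\pp$-divisible groups. They agree modulo an element of valuation greater than $\nu$, so $\nu_\pp(y')=\nu$. The two canonical lines have the same special fibre, so $\varphi_\pp y'\in\Delta(\varphi_\pp y)$. Division by $C$ does not change the $\qq$-divisible group for $\qq\ne\pp$, and $\mathcal G_{y'}/C$ depends only on $\mathcal G_{y'}$. This gives the product decomposition and the claim for $\qq\neq\pp$. Canonical lines are compatible with the Galois action, so the map is defined over $L$.

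Over $\OO/p^{1-\nu}$ we have $\mathcal G_{y'}/C=\mathcal G_{y'}^{(p)}$ by Proposition \ref{pCanonical}(a). Apply Frobenius to the coefficients of the universal deformation of $\mathcal G_y$ over $(\OO_L/p^{1-\nu})[[T_\pp]]$. The result is a universal deformation of $\mathcal G_y^{(p)}$, and in it $\mathcal G_{y'}^{(p)}$ has the coordinates $T_\pp(y')^{(p)}$. Two universal deformations differ by a change of coordinates. Lifting this change of coordinates to $\OO_L$ gives an integral isomorphism $\Psi$ with
\[
\val\bigl(\Phi(T)-\Psi(T^{(p)})\bigr)\ge1-\nu\quad\text{whenever }\val(T)>\nu .
\]
Cauchy's inequalities now give (b).

Finally, $\Theta_1$ is the differential of $\Phi$ at the origin. The Kodaira--Spencer isomorphism identifies the lattice spanned by the $dT_\pp$ with $\bigoplus_\beta\omega_{A,\beta}^{\otimes2}$. The isogeny $A\to A/C$ multiplies the polarisation by an element of valuation one at $\pp$. By functoriality, the codifferential of $\varphi_\pp$ respects the summands and has valuation $2\deg_\beta C-1$ on the summand $\beta$. This number lies in $[1-2\nu,1]$.
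\end{proof}

\section{Some estimates for iterated preimages}\label{sEstimates}

Fix a point $y_0\in\MM(\Cp)$ that is algebraic over $\Q_p$, and apply Assumption \ref{aGamma} to $A_0=A_{y_0}$. Since $\Gamma$ fixes all torsion points of $A_0$, every point of $\MM$ whose abelian variety is isogenous to $A_0$ is an $L$-point. Put
\[
s_0=\frac1{p-1}+\frac12 .
\]
The point of this choice is that the numbers $s_0+m$, for $m\in\Z$, stay away from $p/(p-1)$. That is the valuation at which the two terms $pT$ and $T^p$ are of equal size.

\begin{definition}\label{dBox}
A \emph{box} $\BB$ is given by a point $y$ with $A_y$ isogenous to $A_0$, called its centre, and the following data for each $\pp\mid p$: integers $e,m\ge0$ with $em=0$, and a matrix $M_\pp\in\GL_{d_\pp}(L)$. We call $s=s_0p^{-e}+m$ the \emph{size} at $\pp$. Let $\delta$ be the largest distance from $s$ of the valuation of an elementary divisor of $M_\pp$. We require
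\begin{equation}\label{eBox}
\delta+4\min\{\nu_\pp(y),\eps\}\le4\eps p^{-e}.
\end{equation}
The points of $\BB$ are those of $\Delta(y)$ with $T_\pp=M_\pp w_\pp$ for some $w=(w_\pp)\in\OO^n$. The \emph{label} of such a point is the class modulo $p^{2\eta}$ of the vector obtained from $w$ by raising, for each $\pp$, the entries of $w_\pp$ to the power $p^e$.
\end{definition}

If $\nu_\pp(y)\le\eps$, then \eqref{eBox} gives $s-\delta>\nu_\pp(y)$. So the box lies in the region where Proposition \ref{pShape} applies, and $\nu_\pp$ is constant on it. If $\nu_\pp(y)>\eps$, then $e=0$, and $\nu_\pp>\eps$ on the whole box.

\begin{lemma}\label{lEstimates}
Let $\Phi$, $\Psi$, $\Theta_j$ and $\nu$ be as in Proposition \ref{pShape}. Let $e\ge0$ and $0\le\delta\le4\eps p^{-e}$. Let $M\in\GL_d(L)$ have elementary divisors with valuations in $[s-\delta,s+\delta]$. The congruences below are congruences of restricted power series in $w$.
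\begin{enumerate}
\item
If $s\ge s_0p^{-e}$ and $\Lambda$ is an integral isomorphism with linear part $\Lambda_1$, then
\[
(\Lambda_1M)^{-1}\Lambda(Mw)\equiv w\pmod{p^{2\eta/p^e}}.
\]
\item
If $e=0$ and $s\ge s_0$, then
\[
(\Theta_1M)^{-1}\Phi(Mw)\equiv w\pmod{p^{2\eta}}.
\]
\item
If $s=s_0p^{-e}$ and $\nu\le\eps p^{-e-1}$, there is an $M'\in\GL_d(L)$ whose elementary divisors have valuations in $[(s-\delta)/p,(s+\delta)/p]$ and which satisfies
\[
M^{-1}\Phi(M'w)\equiv w^{(p)}\pmod{p^{2\eta/p^e}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) the terms of degree at least two have valuation at least
\[
2(s-\delta)-(s+\delta)=s-3\delta\ge(\tfrac12-12\eps)p^{-e}\ge2\eta p^{-e}.
\]

In (b) we have $\val((\Theta_1M)^{-1})\ge-(s+\delta+1)$. The contribution of $\Psi$ therefore has valuation at least
\[
p(s-\delta)-(s+\delta+1)\ge\frac{p-1}2-4(p+1)\eps\ge2\eta .
\]
For $j\ge2$ the contribution of $\Theta_j$ has valuation at least
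\[
1-\nu+j(s-\delta-\nu)-(s+\delta+1)\ge s-3\delta-3\nu\ge2\eta .
\]

For (c), let $\Psi_1$ be the linear part of $\Psi$. By \eqref{eRoots} there is a matrix $M'$ over $L$ with $\val(M')\ge(s-\delta)/p$ and $M'^{(p)}\equiv\Psi_1^{-1}M\pmod{p^{1+s-\delta}}$. The mixed terms in the $p$-th power of a sum are divisible by $p$, so
\begin{equation}\label{ePower}
(M'w)^{(p)}\equiv\Psi_1^{-1}Mw^{(p)}\pmod{p^{1+s-\delta}} .
\end{equation}
If $\val(w)=0$, the right side has valuation at most $s+\delta$, which is less than $1+s-\delta$. Hence $\val(M'w)\le(s+\delta)/p$. This proves the claim about the elementary divisors.

There are three contributions to $M^{-1}\Phi(M'w)-w^{(p)}$. The error in \eqref{ePower} gives valuation at least $1-2\delta$. The nonlinear part of $\Psi$ gives at least $s-3\delta$. Since $(s-\delta)/p>\nu$ and $s(1-1/p)\le(p+1)/(2p)\le3/4$, the $\Theta_j$ give at least
\[
1-2\nu+\frac{s-\delta}p-(s+\delta)\ge\frac14-2\nu-2\delta .
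\]
Each of these three numbers is at least $2\eta p^{-e}$.
\end{proof}

\begin{proposition}\label{pMoves}
Let $x$ be a point of a box $\BB$, and let $x'$ arise from $x$ in one of the following ways.
\begin{enumerate}
\item $x'=\varphi_\pp(x)$, where $\nu_\pp(x)=0$ and $\BB$ has $e=0$ at $\pp$.
\item $x'$ is a preimage of $x$ under $\varphi_\pp$, where $\nu_\pp(x)\le\eps$.
\item There is an isogeny $A_x\to A_{x'}$ of degree prime to $p$.
\end{enumerate}
Then $x'$ lies in a box $\BB'$ in which it has the same label as $x$ has in $\BB$.
\end{proposition}

\begin{proof}
Let $y$ be the centre of $\BB$. A congruence modulo $p^{2\eta/p^e}$ becomes a congruence modulo $p^{2\eta}$ when raised to the power $p^e$. So each of the congruences in Lemma \ref{lEstimates} says that labels are preserved. Moreover, a map of unit polydiscs that reduces to the identity is an isomorphism.

In case (c), Proposition \ref{pCoordinates}(c) gives an isomorphism $\psi$ from $\Delta(y)=\Delta(x)$ to $\Delta(x')$. It is also the one attached to the deformed isogeny $A_y\to A_{\psi y}$, so it is defined over $L$. Let $\BB'$ have centre $\psi y$, keep the integers $e$ and $m$, and multiply each $M_\pp$ by the linear part of the corresponding factor of $\psi$. Then Lemma \ref{lEstimates}(a) applies.

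In cases (a) and (b) the factors at $\qq\ne\pp$ are integral isomorphisms, and $\nu_\qq$ does not change. We transport $M_\qq$ by their linear parts in the same way. It remains to treat the factor at $\pp$.

In case (a) we take the centre $\varphi_\pp y$, the matrix $\Theta_1M_\pp$, and $m+1$ in place of $m$. All elementary divisors of $\Theta_1$ have valuation one, so \eqref{eBox} persists. Lemma \ref{lEstimates}(b) applies.

In case (b) put $\nu=\nu_\pp(y)$. Let $y'$ be a preimage of $y$, and apply Proposition \ref{pShape} at $y'$, where $\nu_\pp(y')=\nu/p$.

Suppose first that $m>0$, so that $e=0$. Take the centre $y'$, the matrix $\Theta_1^{-1}M_\pp$, and $m-1$ in place of $m$. The new deviation is at most $\delta+2\nu/p$. Since $\delta+6\nu/p\le\delta+4\nu$, condition \eqref{eBox} persists. By Lemma \ref{lEstimates}(b), $\varphi_\pp$ maps the new box isomorphically onto $\BB$ and preserves labels. The $p^d$ choices of $y'$ thus give $p^d$ sections of a finite \'etale cover of $\BB$ of degree $p^d$. They differ at $y$ and $\BB$ is connected, so they are disjoint and exhaust the cover. One of them passes through $x'$.

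Suppose now that $m=0$. Take the centre $y'$, the matrix $M'$ of Lemma \ref{lEstimates}(c), and $e+1$ in place of $e$. The new deviation is at most $\delta/p$, so \eqref{eBox} persists. The map $\varphi_\pp\colon\BB'\to\BB$ preserves labels. Its reduction is $w_\pp\mapsto w_\pp^{(p)}$ at $\pp$ and the identity elsewhere, so it is finite and flat of degree $p^d$. It is also \'etale. Hence $\BB'$ contains all $p^d$ preimages of each point of $\BB$, and in particular it contains $x'$.
\end{proof}

\begin{definition}\label{dSharp}
Let $Z^\sharp$ be the set of points of $\MM(\Cp)$ from which a point of $Z$ can be reached by the following moves, in this order:
\begin{enumerate}
\item any number of applications of maps $\varphi_\pp$, each at a point with $\nu_\pp=0$;
\item any number of passages to a preimage under some $\varphi_\pp$, each from a point with $\nu_\pp\le\eps$;
\item one isogeny of degree prime to $p$.
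\end{enumerate}
\end{definition}

\begin{proposition}\label{pSharp}
The set $Z^\sharp$ is nowhere dense in $\MM(\Cp)$.
\end{proposition}

\begin{proof}
Let $V$ be open and nonempty, and choose the base point $y_0$ of this section in $V$. For large $m$, the box $\BB_0$ with centre $y_0$, with all $e=0$ and with all $M_\pp=p^{s_0+m}\cdot\mathrm{id}$ lies in $V$. Write $f=\sum c_lf_l$, with modular forms $f_l$ over $L$ and with the $c_l$ linearly independent over $L$. Let $D$ be as in Proposition \ref{pCoordinates}(b), and let $w^*$ be the point given by Proposition \ref{pCriterion}. The points of $\BB_0$ with label $w^*$ form a nonempty open subset of $V$.

Suppose that one of them lies in $Z^\sharp$. Moves of type (a) come first and leave all $e$ equal to zero. So we can apply Proposition \ref{pMoves} at each move. We end with a box $\BB$ that contains a point $z\in Z$ with label $w^*$. Let $M$ be the block diagonal matrix formed from the $M_\pp$ of $\BB$, and put
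\[
h(w)=f(Mw)=\sum_lc_l\,f_l(Mw).
\]
The centre of $\BB$ and the matrix $M$ are defined over $L$, so the $f_l(Mw)$ have coefficients in $L$. By Proposition \ref{pCoordinates}(b), $\deg_Ph\le D$ for every polydisc $P\subset\OO^n$. Proposition \ref{pCriterion} now gives $f(z)\neq0$. This contradicts $z\in Z$.
\end{proof}

\section{The reduction of arbitrary isogenies to Frobenius liftings}\label{sIsogenies}

For $x\in\MM(\Cp)$ and $\pp\mid p$ we consider the Bruhat--Tits tree of homothety classes of lattices in the two-dimensional $F_\pp$-vector space $V_\pp A_x$. The Tate module of $A_x$ is one of its vertices, and the edges at this vertex correspond to the lines in $A_x[\pp]$. A path of length $l$ without backtracking that starts there corresponds to a chain
\[
0=H_0\subset H_1\subset\dots\subset H_l\subset A_x,\qquad H_j\simeq\OO_F/\pp^j .
\]
We call the $j$-th vertex of the path, for $j\ge1$, \emph{good} if $A_x/H_j$ has $\nu_\pp\le\eps$ and its canonical line is the edge leading back to the previous vertex. By Proposition \ref{pCanonical}(b), every step after a good vertex is a passage to a preimage under $\varphi_\pp$, and it ends at a good vertex.

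\begin{lemma}\label{lIrreducible}
Every nonempty open set $V\subset\MM(\Cp)$ contains a point $x$, algebraic over $\Q_p$, with the following property. For each $\pp$ with $\nu_\pp(x)>0$, no $F_\pp$-line in $V_\pp A_x$ is stable under an open subgroup of the Galois group.
\end{lemma}

\begin{proof}
We may assume that $V$ lies in a single disc. Let $\pp$ be a prime with $\nu_\pp>0$ on this disc. The corresponding factor of the abelian variety has good reduction, which is not ordinary at $\pp$. Let $\mathbb D=\bigoplus_\beta\mathbb D_\beta$ be the $\pp$-part of the first rational crystalline cohomology of the special fibre. Each $\mathbb D_\beta$ is a plane over $W[1/p]$.

The Hodge filtration at a point $x$ of the disc defines a line $\xi_\beta(x)\subset\mathbb D_\beta\otimes\Cp$. The map $(\xi_\beta)_\beta$ is the Grothendieck--Messing period map, which is \'etale in the variables $T_\pp$; see \cite[Ch.~5]{RZ96}. The field $W[1/p]$ is closed and nowhere dense in $\Cp$. So there is an algebraic point $x\in V$ such that, for all these $\pp$ and all $\beta$, the line $\xi_\beta(x)$ is not defined over $W[1/p]$.

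Suppose that $V_\pp A_x$ contains a stable line. The representation is crystalline \cite{Fon82}, so we obtain a weakly admissible quotient $\mathbb D'$ of the filtered isocrystal $\mathbb D$, with each $\mathbb D'_\beta$ of dimension one. The kernel of $\mathbb D_\beta\to\mathbb D'_\beta$ is defined over $W[1/p]$, so it differs from $\xi_\beta(x)$. Thus $\mathrm{Fil}^1$ is all of $\mathbb D'\otimes\Cp$, and the $d_\pp$ slopes of $\mathbb D'$ add up to $d_\pp$. No slope exceeds one, so all of them equal one. The special fibre is then ordinary at $\pp$, a contradiction.
\end{proof}

\begin{proposition}\label{pGoodVertex}
Let $x$ be as in Lemma \ref{lIrreducible}. There are an integer $l_0$ and a neighbourhood $V_0$ of $x$ such that, for all $x'\in V_0$ and all $\pp$ with $\nu_\pp(x')>0$, every path of length $l_0$ without backtracking from the vertex of $x'$ contains a good vertex.
\end{proposition}

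\begin{proof}
The condition $\nu_\pp>0$ is constant on $\Delta(x)$. Fix a $\pp$ for which it holds, and put $A=A_x$. The Hodge--Tate map $T_p(A^\vee)\to\omega_A$ is functorial, continuous and Galois equivariant, and its image spans $\omega_A\otimes\Cp$ \cite[\S4]{Tat67}. So its components
\[
\mathrm{HT}_\beta\colon T_\pp(A^\vee)\to\omega_{A,\beta}
\]
are nonzero. The kernel of $\mathrm{HT}_\beta$ is an $\OO_{F_\pp}$-submodule of rank at most one that is stable under an open subgroup of the Galois group. Since $A^\vee$ is isogenous to $A$, Lemma \ref{lIrreducible} shows that it is zero. The set $T_\pp(A^\vee)\setminus pT_\pp(A^\vee)$ is compact. Hence there is a $b$ with $\val\mathrm{HT}_\beta(t)\le b$ for all $t$ in this set and all $\beta$.

Consider a path of length $l$ with its chain $(H_j)$. The map $T_\pp((A/H_l)^\vee)\to T_\pp(A^\vee)$ has cokernel $\OO_F/\pp^l$, so its image contains an element $t$ not divisible by $p$. By functoriality $\mathrm{HT}_\beta(t)$ lies in the image of $\omega_{A/H_l,\beta}$. Therefore $\deg_\beta H_l\le b$, and
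\[
\sum_{j=1}^l\sum_\beta\deg_\beta(H_j/H_{j-1})\le d_\pp b .
\]
For $l=l_0\ge\max\{1,d_\pp b/\eps\}$ there is thus a $j$ with $\deg_\beta(H_j/H_{j-1})\le\eps$ for all $\beta$.

Paths of length $l_0$ form a finite \'etale cover of $\MM_{\Cp}$. On its $\Cp$-points the partial degrees are locally constant, because locally they are valuations of invertible analytic functions. So such a $j$ exists for every path from every point near $x$. By \eqref{eComplement} and Proposition \ref{pCanonical}(c), the $j$-th vertex is good. Only finitely many $\pp$ occur, so $l_0$ and $V_0$ can be chosen for all of them together.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tHilbert}]
Let $V\subset\MM(\Cp)$ be open and nonempty. By Lemma \ref{lIrreducible} it contains a nonempty open set $V_0$ as in Proposition \ref{pGoodVertex}. Let $Z^\flat$ be the set of points from which a point of $Z^\sharp$ can be reached by dividing at most $l_0$ times by a line at each $\pp\mid p$. This is the union of the images of $Z^\sharp$ under finitely many finite \'etale correspondences. By Proposition \ref{pSharp} and Remark \ref{rLevel} it is nowhere dense. So it suffices to prove
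\[
\Isog(Z)\cap V_0\subset Z^\flat .
\]

Let $x\in V_0$, and let $A_x\to A_z$ be an isogeny with $z\in Z$. For each $\pp$ it determines a vertex $v_\pp$ in the tree of $V_\pp A_x$. Consider the path without backtracking from the vertex of $x$ to $v_\pp$. There are three cases.
\begin{enumerate}
\item
$\nu_\pp(x)=0$. Then $\nu_\pp=0$ at every vertex. By Proposition \ref{pCanonical}(b), a non-canonical step ends at a good vertex. So the path consists of applications of $\varphi_\pp$ followed by passages to preimages. Put $j_\pp=0$.
\item
$\nu_\pp(x)>0$, and the path has length at most $l_0$. Let $j_\pp$ be its length.
\item
$\nu_\pp(x)>0$, and the path is longer. Let $j_\pp\le l_0$ be the index of a good vertex. The rest of the path consists of passages to preimages.
\end{enumerate}
Steps at one prime affect neither the vertex nor the Hasse invariants at any other prime. Let $y$ be the point reached from $x$ by the first $j_\pp$ steps at each $\pp$. From $y$, moves of types (a) and (b) in Definition \ref{dSharp} lead to a point $y'$ whose vertex is $v_\pp$ for all $\pp$.

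The resulting quasi-isogeny $A_{y'}\to A_z$ matches the Tate modules at each $\pp$ up to a scalar. After multiplication by a suitable element of $F^\times$, it becomes an isogeny of degree prime to $p$. Hence $y\in Z^\sharp$ and $x\in Z^\flat$.
\end{proof}

\begin{remark}\label{rLimits}
The argument of this section depends on the fact that the building of the group at $p$ is a product of trees, with one lifting of Frobenius for each tree. For $\mathrm{GSp}_{2g}$ with $g\ge2$, the lifting of Frobenius accounts for only one direction in the building. This is why Theorem \ref{tBounded} keeps a boundedness hypothesis at $p$.
\end{remark}

\end{document}
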